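\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\sys}{\operatorname{sys}}
\newcommand{\ov}{\operatorname{ov}}

\begin{document}

\title[Optimal growth tightness]{Optimal growth tightness for acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let an acylindrically hyperbolic group act geometrically on a geodesic metric space, for instance on a Cayley graph, with growth rate $\delta$. We prove that killing an element of length $\ell$ outside the finite radical lowers the growth rate by at least $c\exp(-\delta\ell/2)$. For every such action, this bound is optimal up to the constant. On the way we show that all these actions have purely exponential growth. We also prove that a proper action of a non-elementary group, with a contracting element and finite growth rate, is growth tight if and only if it is statistically convex-cocompact.
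\end{abstract}

\maketitle

\section{Introduction}

Growth tightness, a notion due to Grigorchuk and de la Harpe \cite{GH}, asks that the growth rate of a group detect every essential new relation. Let $G$ act properly by isometries on a geodesic metric space $(Y,d)$ with a basepoint $o$. Put $|g|=d(o,go)$, so that $B(n)=\{g\in G:|g|\le n\}$ is finite. The \textit{growth rate} of $A\subset G$ is
$$\delta_A=\limsup_{n\to\infty}n^{-1}\ln\sharp(A\cap B(n)).$$
We always assume that $\delta_G<\infty$. For a subgroup $H$, define $\delta_{G/H}$ in the same way by counting the cosets $Hg$ that meet $B(n)$. The action is \textit{geometric} if it is also cocompact. Word metrics correspond to the actions on Cayley graphs of finite generating sets.

\begin{defn}
The action is \textit{growth tight} if $\delta_{G/\Gamma}<\delta_G$ for every infinite normal subgroup $\Gamma$.
\end{defn}

Growth tightness was proved for hyperbolic groups by Arzhantseva--Lysenok \cite{AL}, for free products by Sambusetti \cite{Sam}, and for geometrically finite groups with a parabolic gap by Dal'Bo--Peign\'e--Picaud--Sambusetti \cite{DPPS}. Yang \cite{Y1} proved it for every geometric action of a non-elementary group with a contracting element. That theorem has been extended in two directions. Cocompactness was weakened to statistical convex-cocompactness in \cite{ACT,Y2}. More recently, Ding and Yang \cite{DY3} proved growth tightness for every word metric on an acylindrically hyperbolic group, with no contracting element assumed in the Cayley graph.

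These statements are qualitative. The gap $\delta_G-\delta_{G/\Gamma}$ can be arbitrarily small when the new relations are long \cite{Shu,Er,HLY,DY2}, and it is natural to ask how small. We answer this question up to a multiplicative constant.

An acylindrically hyperbolic group $G$ has a largest finite normal subgroup $K(G)$, its \textit{finite radical} \cite{DGO}. The \textit{systole} of an infinite normal subgroup $\Gamma$ is
$$\sys(\Gamma)=\min\{|h|:h\in\Gamma\setminus K(G)\}.$$
Our main result is the following.

\begin{thm}\label{main}
Suppose that an acylindrically hyperbolic group $G$ acts geometrically on a geodesic metric space. There are constants $c,C>0$ with the following properties.
\begin{enumerate}
\item Every infinite normal subgroup $\Gamma$ satisfies
$$\delta_G-\delta_{G/\Gamma}\ \ge\ c\exp\bigl(-\tfrac12\delta_G\sys(\Gamma)\bigr).$$
\item For every large $\ell$ there is an infinite normal subgroup $\Gamma$ such that $|\sys(\Gamma)-\ell|\le C$ and
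$$\delta_G-\delta_{G/\Gamma}\ \le\ C\exp\bigl(-\tfrac12\delta_G\sys(\Gamma)\bigr).$$
\end{enumerate}
\end{thm}

To our knowledge, this is new even for hyperbolic groups. A non-elementary group acting properly with a contracting element is acylindrically hyperbolic \cite{BBF,Osin}, so Theorem \ref{main} sharpens both the main theorem of \cite{Y1} and the growth tightness theorem of \cite{DY3}. For example, it applies to all word metrics on non-elementary relatively hyperbolic groups, on mapping class groups of closed hyperbolic surfaces, and on $\mathrm{Out}(F_n)$ for $n\ge2$.

The proof rests on a second result, which is of independent interest.

\begin{thm}\label{pure}
Under the same assumptions, the growth is purely exponential: there is $C\ge1$ such that
$$C^{-1}e^{\delta_Gn}\le\sharp B(n)\le Ce^{\delta_Gn}\qquad\text{for all }n\ge0.$$
\end{thm}

This was known in the presence of a contracting element \cite{Y2}. For general word metrics, Ding and Yang \cite{DY2} obtained the upper bound $e^{\delta_Gn+o(n)}$, and they asked whether mapping class groups have purely exponential growth. In \cite{DY3} they show that the number of conjugacy classes meeting $B(n)$ is comparable to $\sharp B(n)/n$, and that the conjugacy growth series is transcendental provided the growth is purely exponential. Their results and Theorem \ref{pure} together confirm a conjecture of Antol\'in and Ciobanu \cite{AC}.

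\begin{cor}
For every finite symmetric generating set of an acylindrically hyperbolic group, the number of conjugacy classes meeting $B(n)$ is comparable to $e^{\delta_Gn}/n$, and the conjugacy growth series is transcendental.
\end{cor}

We next determine how far cocompactness can be relaxed. For $r>0$, let $\mathcal O_r$ be the set of $g\in G$ for which some geodesic between the closed $r$-balls about $o$ and $go$ has its interior outside the closed $r$-neighborhood of $Go$. The action is \textit{statistically convex-cocompact} (SCC) if $\delta_{\mathcal O_r}<\delta_G$ for some $r$; see \cite{ACT,Y2}.

\begin{thm}\label{scc}
Suppose that an acylindrically hyperbolic group $G$ acts properly on a geodesic metric space.
\begin{enumerate}
\item If the action is SCC, then it is growth tight. More generally, $\delta_{G/H}<\delta_G$ for every subgroup $H$ whose conjugates all meet a fixed finite set $P\subset G\setminus K(G)$.
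\item If the action has a contracting element, then it is growth tight if and only if it is SCC.
\end{enumerate}
\end{thm}

Subgroups $H$ as in (1) are called \textit{confined}. Statement (1) was known for actions with a contracting element \cite{DY1} and for word metrics \cite{DY3}. The new part of (2) is the necessity of SCC.

Let us indicate where the factor $1/2$ in Theorem \ref{main} comes from. Cut $h\in\Gamma$ in the middle, as $h=uv^{-1}$. For shortest coset representatives $a,b$, the products $aub$ and $avb$ agree in $G/\Gamma$. We show that, after bounded corrections and for typical $a,b$, the longer of the two products determines $(a,b)$ up to boundedly many choices. Thus representatives can be multiplied almost freely at the cost $|h|/2$, and Theorem \ref{pure} limits how many of them there can be. Without a contracting element, geodesics need not follow such products, and we control them statistically.

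The paper is organized as follows. Section 2 discusses products that are aligned in a quasi-tree. Theorem \ref{pure} is proved in Section 3. Section 4 introduces tempered chains, which replace the contracting property. The two parts of Theorem \ref{main} are proved in Sections 5 and 6, and Theorem \ref{scc} in Section 7. Section 8 lists some questions.

\section{Aligned products}

From now on, $G$ is acylindrically hyperbolic and acts properly on $(Y,d)$. We write $\delta=\delta_G$ and $d(g,h)=|g^{-1}h|$.

\subsection{Notations and conventions}
By Balasubramanya \cite{Bal}, $G$ has a generating set, usually infinite, whose Cayley graph $(X,\rho)$ is a quasi-tree on which $G$ acts acylindrically and non-elementarily. We use acylindricity in the following form. For each $r$ there are $\Delta(r),N(r)$ such that, for all $x,y,x',y'\in X$ with $\rho(x,y)\ge\Delta(r)$,
\begin{equation}\label{acyl}
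\sharp\{g\in G:\rho(gx,x')\le r,\ \rho(gy,y')\le r\}\le N(r).
\end{equation}
Put $\|g\|=\rho(1,g)$, and fix a geodesic $[1,g]$ in $X$ with vertices $g(0),\dots,g(\|g\|)$. Gromov products $(x|y)_z$ are always taken in $X$, and $(x|y)=(x|y)_1$.

By Kerr \cite{Kerr}, a quasi-tree is $(1,\kappa)$-quasi-isometric to a simplicial tree for some $\kappa$. So we may fix a map $\pi$ from $G$ to the vertex set of a tree $T$ with
$$|d_T(\pi x,\pi y)-\rho(x,y)|\le\kappa\qquad(x,y\in G).$$
The map need not be equivariant. We call $[x,y]_T=[\pi x,\pi y]$ the \textit{trace} of the pair $(x,y)$. Distances and Gromov products in $X$ can be read in $T$ up to a uniformly bounded error, and we do so freely.

The next lemma is a form of geometric separation; compare \cite{Sisto,MS}.

\begin{lem}\label{gate}
There is an integer $D\ge1$ with the following property. For each $L$ there is $R(L)$ such that, if $d(x,y),d(x',y')\le L$ and the traces $[x,y]_T$, $[x',y']_T$ share a segment of length $D$, then $d(x,x')\le R(L)$.
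\end{lem}

\begin{proof}
Put $z=x^{-1}y$ and $z'=x'^{-1}y'$. The element $x^{-1}x'$ takes two vertices of $[1,z']$, at distance at least $D-O(\kappa)$ from each other, to within $O(\kappa)$ of two vertices of $[1,z]$. There are finitely many choices of $z,z'\in B(L)$ and of these vertices. If $D$ is large, then \eqref{acyl} leaves finitely many possibilities for $x^{-1}x'$.
\end{proof}

A segment of $T$ made of $D$ edges will be called a \textit{gate}.

\subsection{Connectors}
By \cite[Propositions 2 and 6]{BF}, there are infinitely many loxodromic elements for $X$, no two of which have conjugate nontrivial powers. Fix such elements $t,t_1,\dots,t_\nu$ with $\nu\ge3$. After passing to a power, we assume that $\langle t\rangle$ is normal in the maximal elementary subgroup $E(t)$. The element $t$ is reserved for Section 6. The elements of
$$F=\{t_i^{\pm m_0}:1\le i\le\nu\}$$
are called \textit{connectors}. We take $m_0$ so large that $\lambda=\min_{f\in F}\|f\|$ exceeds finitely many constants, independent of $m_0$, which arise in Lemmas \ref{align}, \ref{count}, \ref{ovglue} and \ref{pingpong}. In those lemmas and in this subsection, $O(1)$ is independent of $m_0$.

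Distinct connectors have Gromov product $O(1)$. Hence there is $\theta_1=O(1)$ such that
\begin{equation}\label{one}
\text{for each }g\in G,\text{ at most one }f\in F\text{ has }(g|f)>\theta_1.
\end{equation}
We say that $f$ \textit{suits} $h$ if $(f^{-1}|h)\le\theta_1$ and $(f^{-1}|h^{-1})\le\theta_1$. At most two connectors fail to suit a given $h$.

\begin{lem}\label{conj}
There are $\theta_2\ge\theta_1$, independent of $m_0$, and a finite set $\Omega\subset G$ such that $(h^{-1}f^{-1}|f^{-1})\le\theta_2$ whenever $h\notin\Omega$ and $f$ suits $h$.
\end{lem}

\begin{proof}
Put $g=h^{-1}$ and $\phi=f^{-1}$, and suppose that $(g\phi|\phi)>\theta_2$. We have $(g|g\phi)=\|g\|-(g^{-1}|\phi)\ge\|g\|-\theta_1$, and so
$$\theta_1\ge(g|\phi)\ge\min\{\|g\|-\theta_1,\theta_2\}-O(1).$$
For a large integer $\theta_2$ this gives $\|g\|\le2\theta_1+O(1)$. Thus $g$ moves both $1$ and $\phi(\theta_2)$ by at most a constant $r$ independent of $\theta_2$. If $\theta_2\ge\Delta(r)$, then \eqref{acyl} leaves finitely many possibilities for $g$.
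\end{proof}

A connector $f$ \textit{fits between} $g$ and $g'$ if $(g^{-1}|f)\le\theta_2$ and $(f^{-1}|g')\le\theta_2$. By \eqref{one}, each of these two conditions excludes at most one connector. The following is a version of the admissible path and extension lemmas of \cite{Y1,Y2}.

\begin{lem}\label{align}
There is $\theta=O(1)$ such that each of the following products is \emph{aligned}, meaning that $(p|p'')_{p'}\le\theta$ for any three of its initial subproducts $p,p',p''$ taken in order, the empty one included.
\begin{enumerate}
\item $g_0\cdot f_1\cdot g_1\cdots f_k\cdot g_k$, where $f_{i+1}$ fits between $f_ig_i$ and $g_{i+1}$ for $0\le i<k$, with $f_0=1$.
\item $a\cdot f\cdot h\cdot f^{-1}\cdot a^{-1}$, where $h\notin\Omega$, $f$ suits $h$, and $(a^{-1}|f)\le\theta_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $y_i=f_ig_i$. For $i\ge1$ we have $(f_i|y_i)\ge\lambda-\theta_2$. Hence $\|y_i\|\ge\lambda-\theta_2$ and $(y_{i-1}^{-1}|y_i)\le\theta_2+O(1)$. So in the product $y_0\cdots y_k$ the traces of consecutive factors overlap by $O(1)$, and all but the first are much longer than these overlaps. Their concatenation in $T$ is therefore a geodesic with spurs of length $O(1)$. Finally, the image of $y_0\cdots y_{i-1}f_i$ is within $O(1)$ of the trace of the factor $y_i$. This proves (1). By Lemma \ref{conj}, (2) is a special case.
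\end{proof}

\begin{lem}\label{count}
There is $N_0$ such that, for all $x\in G$, $f\in F$ and $r\ge0$, there are at most $N_0$ aligned products $x=p\cdot f\cdot p'$ with $\|p\|=r$.
\end{lem}

\begin{proof}
The element $p$ takes $1$ and $f$ to within $O(1)$ of two points of $[1,x]$ determined by $r$ and $\|f\|$. As $\lambda$ is large, \eqref{acyl} applies.
\end{proof}

\section{Purely exponential growth}

In the rest of the paper, $c$ and $C$ denote positive constants that may change from line to line. In Sections 3--6 they depend only on the action and on the choices made in Section 2, never on a normal subgroup.

\subsection{Poincar\'e series}
For $E\subset G$ put
$$\Theta_E(s)=\sum_{g\in E}e^{-s|g|},\qquad\mu(E)=\Theta_E(\delta).$$
We call $\mu(E)$ the \textit{mass} of $E$. The next lemma is a variant of the critical gap criterion of \cite{DPPS}, in which the evaluation map need not be injective.

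\begin{lem}\label{glue}
Let $r\ge1$, and let $E$ be a finite set of elements with $\|g\|\le r$. Let $E_k$ be the set of values of the aligned products $g_1\cdot f_1\cdots g_k\cdot f_k$ with $g_i\in E$ and $f_i\in F$. Then
$$\Theta_{E_k}(s)\ge\bigl(c\,\Theta_E(s)/r\bigr)^k\qquad(k\ge1,\ 0\le s\le\delta+1).$$
\end{lem}

\begin{proof}
By Lemma \ref{align}, each tuple in $E^k$ gives such a product $x$, and $|x|\le\sum|g_i|+Ck$. The tuple is determined by the connectors and the elements $p_i=g_1f_1\cdots g_i$. Consecutive numbers $\|p_i\|$ differ by at most $r+C$, so there are at most $(Cr)^k$ possible sequences of them. By Lemma \ref{count}, a given $x$ arises from at most $(Cr)^k$ tuples.
\end{proof}

\begin{cor}\label{mass}
We have $\mu\{g:\|g\|\le r\}\le Cr$ for all $r\ge1$.
\end{cor}

\begin{proof}
For $s>\delta$ we have $\Theta_{E_k}(s)\le\Theta_G(s)<\infty$ for all $k$. So $\Theta_E(s)\le r/c$ for $s$ close to $\delta$. Let $s$ decrease to $\delta$, and take the supremum over $E$.
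\end{proof}

\subsection{Chains}
Until the end of Section 6, the action on $Y$ is geometric, so $\delta>0$. Choose an integer $M_0$ such that $Go$ is $M_0$-dense in $Y$, and put $M=2M_0+1$.

A \textit{chain} with $m$ steps is a sequence $(x_0,\dots,x_m)$ in $G$ such that
$$\bigl|d(x_i,x_j)-|i-j|\bigr|\le M\qquad\text{for all }i,j.$$
Its \textit{label} is $x_0^{-1}x_m$ and its \textit{trace} is $[x_0,x_m]_T$. Subchains $(x_i,\dots,x_j)$ and translates of chains are chains. By following a geodesic from $o$ to $go$, we fix for each $g$ a chain $\gamma_g$ from $1$ to $g$ with $m(g)=\lfloor|g|\rfloor+1$ steps. As $B(M+1)$ is finite, there is $\Lambda$ bounding the length of every step of a chain, both in $X$ and in $T$. In particular
\begin{equation}\label{lip}
\|g\|\le\Lambda(|g|+1).
\end{equation}

Let $S_m$ be the set of labels of chains with $m$ steps. Every $g$ lies in at least one and at most $2M+1$ of these sets, and $S_{m+n}\subset S_mS_n$. Fekete's lemma gives
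\begin{equation}\label{fekete}
\sharp S_m\ge e^{\delta m}.
\end{equation}
The same definitions make sense in an infinite quotient $G/\Gamma$ with the quotient length, and with the same $M$. If $g$ is shortest in its coset, then a geodesic from $o$ to $go$ embeds isometrically in $Y/\Gamma$, so $\gamma_g$ projects to a chain. The corresponding sets $\bar S_m\subset G/\Gamma$ therefore satisfy
\begin{equation}\label{feketebar}
\sharp\bar S_m\ge e^{\delta_{G/\Gamma}m}.
\end{equation}

The last step of the next proof follows an idea used by Hutchcroft \cite{Hut} for self-avoiding walks.

\begin{proof}[Proof of Theorem \ref{pure}]
The lower bound follows from \eqref{fekete}. Put $a_m=e^{-\delta m}\sharp S_m$. By \eqref{lip} and Corollary \ref{mass}, $\sum_{j=0}^ma_j\le C(m+1)$. For $0\le j\le m$ we have
$$\sqrt{a_m}\le\sqrt{a_ja_{m-j}}\le\tfrac12(a_j+a_{m-j}).$$
Averaging over $j$ gives $\sqrt{a_m}\le C$. The upper bound follows by summing over $m\le n+1$.
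\end{proof}

\begin{lem}\label{pattern}
Let $W\subset G$ and $0\le i\le m$. Consider the elements $g$ with $m(g)=m$ such that some subchain of $\gamma_g$, starting or ending at the index $i$, has its label in $W$. They have total mass at most $C\mu(W)$.
\end{lem}

\begin{proof}
If the subchain starts at $i$ and has $j$ steps, then $g\in S_i(W\cap S_j)S_{m-i-j}$. By Theorem \ref{pure}, these $g$ have mass at most $C\mu(W\cap S_j)$. Sum over $j$. The other case is symmetric.
\end{proof}

\section{Tempered chains}

We show that most chains advance linearly in $X$ at all but very small scales, and that two such chains come close in $G$ when their traces have a long overlap.

\subsection{Linear progress}
A gate is \textit{$L$-fast} for a chain $(x_i)$ if it lies in $[x_i,x_j]_T$ for some $i<j\le i+L$. Here $L$ is a positive integer.

\begin{lem}\label{fast}
In the trace of a chain with $m$ steps, all but at most $Dm/L$ gates are $L$-fast.
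\end{lem}

\begin{proof}
Project $\pi x_0,\pi x_L,\pi x_{2L},\dots,\pi x_m$ to the trace. At most $Dm/L$ gates of the trace have one of these projections in their interior. Any other gate lies between two consecutive projections.
\end{proof}

For word metrics, the next two statements are essentially the anchored length estimate and the growth gap for short displacement of Ding and Yang \cite{DY3}. We include proofs for our setting.

\begin{lem}\label{back}
Let $\alpha>0$. For all sufficiently large $b$, every chain with $qb$ steps, $q\ge1$, satisfies
$$\sum_{j=1}^q\rho(x_{(j-1)b},x_{jb})\le\rho(x_0,x_{qb})+\alpha qb.$$
\end{lem}

\begin{proof}
Choose a root of $T$. For an edge $e$ far enough from the root, let $\sigma(e)$ be the gate that starts with $e$ and runs towards the root. Distinct edges give distinct gates. Let $I_j$ be the trace of the $j$-th block $(x_{(j-1)b},\dots,x_{jb})$. Fix $L\ge4D/\alpha$ and put $R_1=R(L+M)+M$.

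Consider the pairs $(e,j)$ with $e$ an edge of $I_j$. Call such a pair \textit{good} if $\sigma(e)\subset[x_i,x_{i'}]_T$ for some indices $i<i'\le i+L$ in the $j$-th block, with $i$ more than $R_1$ away from both ends of the block. The segment $I_j$ contains $\sigma(e)$ for all but $2D$ of its edges. All but $Db/L$ of these gates are $L$-fast for the block. Moreover, at most $2\Lambda(R_1+L)$ edges lie in the traces of its first and last $R_1+L$ steps. So for each $j$ at most $Db/L+C_L$ pairs fail to be good, where $C_L$ is independent of $b$.

By Lemma \ref{gate}, no edge belongs to two good pairs. Hence the number of edges lying in exactly one $I_j$ is at least the number of good pairs minus the number of other pairs. Each such edge separates $\pi x_0$ from $\pi x_{qb}$. Writing $|I|$ for the length of a segment, we get
$$d_T(\pi x_0,\pi x_{qb})\ge\sum_j|I_j|-2q(Db/L+C_L).$$
The lemma follows once $\alpha b/2\ge2C_L+2\kappa$.
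\end{proof}

\begin{prop}\label{slow}
There are $\epsilon,\eta\in(0,1)$ such that the sets
$$Z_r=\bigcup_{m\ge r}\{g\in S_m:\|g\|<\epsilon m\}$$
satisfy $\mu(Z_r)\le Ce^{-\eta r}$ for all $r\ge0$.
\end{prop}

\begin{proof}
Let $\alpha>0$ be small. Apply Corollary \ref{mass} with radius $8\alpha b_0$, for large $b_0$, and average over $b\in[b_0,2b_0]$. We obtain arbitrarily large $b$ with
$$\sharp\{g\in S_b:\|g\|\le4\alpha b\}\le C'\alpha e^{\delta b},\qquad\sharp S_b\le C'e^{\delta b},$$
where $C'$ is independent of $\alpha$ and $b$. Fix $\alpha<1$ with $2C'\sqrt\alpha\le1/2$. Then fix such a $b$ for which Lemma \ref{back} holds, and put $\epsilon=\alpha/2$.

Let $g\in S_m$ satisfy $\|g\|<\epsilon m$, with $m$ large. Cut a chain with label $g$ into $q=\lfloor m/b\rfloor$ blocks and a remainder. By Lemma \ref{back}, the $\rho$-lengths of the block labels sum to at most $\epsilon m+\Lambda b+\alpha qb\le2\alpha qb$. So at least half of these lengths are at most $4\alpha b$. The number of such $g$ is therefore at most
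$$C\,2^q\alpha^{q/2}(C'e^{\delta b})^q\le C\,2^{-q}e^{\delta m}.$$
Multiply by $e^{-\delta(m-M)}$ and sum over $m\ge r$.
\end{proof}

\subsection{Meeting of tempered chains}

\begin{defn}
Let $r_0\ge1$. A chain $(x_0,\dots,x_m)$ is \textit{$r_0$-tempered} if $\rho(x_i,x_j)\ge\epsilon(j-i)$ whenever
$$j-i\ge r_0+2\eta^{-1}\ln(1+\min\{i,m-j\}).$$
An element $g$ is $r_0$-tempered if $\gamma_g$ is.
\end{defn}

Lemma \ref{pattern} and Proposition \ref{slow} give, for every $m$,
\begin{equation}\label{untempered}
\mu\{g:m(g)=m,\ g\text{ is not $r_0$-tempered}\}\le C\sum_{i\ge0}\frac{e^{-\eta r_0}}{(1+i)^2}\le Ce^{-\eta r_0}.
\end{equation}

It is important that the radius $R_0$ in the next lemma does not depend on $r_0$.

\begin{lem}\label{meet}
There are $R_0,C_1$ such that the following holds for all $r_0\ge1$ and $r\ge0$. Let $\gamma,\gamma'$ be $r_0$-tempered chains whose traces contain a common edge path $J$. Assume that each trace has an endpoint within $r$ of $J$, and that
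$$|J|\ge C_1(r_0+\ln(1+r)).$$
Then there are $p\in\gamma$ and $p'\in\gamma'$ with $d(p,p')\le R_0$. Moreover, $d(q,p)\le C_1(|J|+d_T(\pi q,J))$ for each endpoint $q$ of either chain.
\end{lem}

\begin{proof}
Write $\gamma=(x_0,\dots,x_m)$ and $J=[\xi,\xi']$, oriented along the trace of $\gamma$. Project the points $\pi x_i$ to this trace. Let $j$ be the first index whose projection is at or beyond $\xi'$. Let $i<j$ be the last index whose projection is at or before $\xi$. Then $J\subset[x_i,x_j]_T$, and $\pi x_i,\pi x_j$ are within $\Lambda$ of $\xi,\xi'$ respectively. As $\gamma$ is tempered,
\begin{equation}\label{ends}
i\le r_0+\rho(x_0,x_i)/\epsilon,\qquad m-j\le r_0+\rho(x_j,x_m)/\epsilon.
\end{equation}
Thus $\min\{i,m-j\}\le r_0+(r+C)/\epsilon$. If $C_1$ is large, the threshold for the pair $(i,j)$ in the definition of a tempered chain is at most $|J|$. Since $\rho(x_i,x_j)\le|J|+C$, it follows that $j-i\le2|J|/\epsilon$. In the same way, $\gamma'$ has a subchain with at most $2|J|/\epsilon$ steps whose trace contains $J$.

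Take $L=\lceil16D/\epsilon\rceil$. The segment $J$ contains more than $|J|/2$ gates. By Lemma \ref{fast}, at most $|J|/4$ of them fail to be $L$-fast for one of the two subchains. So some gate is $L$-fast for both. Lemma \ref{gate} gives points $p,p'$ on the subchains with $d(p,p')\le R_0:=R(L+M)$. The last assertion follows from \eqref{ends} and $j-i\le2|J|/\epsilon$, together with the same bounds for $\gamma'$.
\end{proof}

\begin{cor}\label{land}
For each $\beta\ge0$ there is $C_2$ such that the following holds with
$$\psi(r)=C_2(r_0+\ln(1+r)).$$
Let $\gamma,\gamma'$ be $r_0$-tempered chains having endpoints $q,q'$ respectively with $\rho(q,q')\le r+\beta$. Suppose that their traces share a segment of length at least $\psi(r)$, one end of which is within $\beta$ of $\pi q'$. Then
$$d(q',\gamma)\le\psi(r),\qquad d(q,q')\le C_2r+\psi(r).$$
\end{cor}

\begin{proof}
Apply Lemma \ref{meet} to the subsegment at that end of length $\lceil C_1(r_0+\ln(1+r+2\beta+\kappa))\rceil$.
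\end{proof}

\section{Proof of Theorem \ref{main}: the lower bound}

The lower bound is a consequence of the following statement.

\begin{prop}\label{key}
There are $\ell_0$ and $C_*\ge1$ with the following property. Let $\Gamma$ be a normal subgroup containing an element $h$ with $\ell=|h|\ge\ell_0$. If
$$e^{\delta\ell/2}\le n\le e^{\delta\ell}\qquad\text{and}\qquad\delta-\delta_{G/\Gamma}\le1/n,$$
then $n\le C_*e^{\delta\ell/2}$.
\end{prop}

We fix $\Gamma,h,n$ as in the proposition, and enlarge $\ell_0$ whenever necessary. In particular $h\notin\Omega$, and $G/\Gamma$ is infinite. Let $u$ be a middle point of $\gamma_h$ and put $v=h^{-1}u$. Then $h=uv^{-1}$. A \textit{marker} is an element $fuf'$ or $fvf'$ with $f,f'\in F$. The number of markers is bounded, and each marker $z$ satisfies $\bigl||z|-\ell/2\bigr|\le C$ and $\|z\|\le C\ell$.

\subsection{Two occurrences of a marker}
Suppose that $x=a\cdot z\cdot b=\tilde a\cdot z\cdot\tilde b$ are two aligned products, with $r=\|\tilde a\|-\|a\|\ge0$. The geodesics $a[1,z]$ and $\tilde a[1,z]$ run along $[1,x]$, starting at the parameters $\|a\|$ and $\|a\|+r$. So the following statements hold with a constant $\beta$ that depends only on $\theta$ and $\kappa$.
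\begin{enumerate}
\item[(O1)] We have $\rho(a,\tilde a)\le r+\beta$. The traces $[1,a]_T$ and $[1,\tilde a]_T$ share a segment of length at least $\|a\|-\beta$ that ends within $\beta$ of $\pi a$.
\item[(O2)] If $r\le\|z\|$, then $a^{-1}\tilde a$ belongs to
$$\Sigma_r(z)=\{e\in G:\rho(e\cdot z(i),z(i+r))\le\beta\text{ for }0\le i\le\|z\|-r\}.$$
\item[(O3)] If $r'=r-\|z\|>\beta$, then $\rho(az,\tilde a)\le r'+\beta$. The traces $[az,x]_T$ and $[1,\tilde a]_T$ share a segment of length at least $r'-\beta$ that starts within $\beta$ of $\pi(az)$.
\end{enumerate}
We use the function $\psi$ of Corollary \ref{land} for this $\beta$.

\subsection{Typical representatives}
Choose a shortest representative in each coset of $\Gamma$. Let $A$ be the set of chosen representatives with $n/2\le|g|\le n$. By \eqref{feketebar} and the assumption $\delta-\delta_{G/\Gamma}\le1/n$, we have
$$\mu(A)\ge c_0n$$
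for a constant $c_0>0$. Put $R'=2R_0+6M$.

\begin{lem}\label{typical}
There are constants $r_0,s_0,r_1$, independent of $\Gamma,h,n$, with $r-\beta\ge\psi(r)$ for all $r\ge r_1$, such that the following holds for large $\ell$. The set $A'$ of elements $g\in A$ satisfying (a)--(d) has mass at least $c_0n/2$.
\begin{enumerate}
\item[(a)] The element $g$ is $r_0$-tempered.
\item[(b)] The coset $\Gamma g$ contains at most $s_0$ elements of length at most $|g|+R'$.
\item[(c)] If $z$ is a marker, $r_1\le r\le\|z\|-r_1$ and $e\in\Sigma_r(z)$, then $d(ge^{-1},\gamma_g)>\psi(r)$.
\item[(d)] If $z$ is a marker and $d(y,g)\le\ell^3$, then $y$ and $yz$ are not both within $d$-distance $\sqrt\ell$ of $\gamma_g$.
\end{enumerate}
\end{lem}

\begin{proof}
We arrange that each condition removes mass at most $c_0n/8$. For (a), choose $r_0$ by \eqref{untempered}. Distinct elements of $A$ lie in distinct cosets, so those violating (b) have mass at most $e^{\delta R'}\mu(B(n+R'))/s_0\le Cn/s_0$. This determines $s_0$.

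If $g$ violates (c), then a terminal subchain of $\gamma_g$ has its label in
$$W=\bigcup_z\ \bigcup_{r_1\le r\le\|z\|-r_1}B(\psi(r))\,\Sigma_r(z).$$
Take $r_1\ge\Delta(\beta)$. Then $\sharp\Sigma_r(z)\le N(\beta)$ by \eqref{acyl}. Each element of $\Sigma_r(z)$ has $d$-length at least $r/\Lambda-C$ by \eqref{lip}. Hence
$$\mu(W)\le C\sum_{r\ge r_1}\exp\bigl(2\delta\psi(r)-\delta r/\Lambda\bigr).$$
This tends to zero as $r_1\to\infty$, because $\psi$ is logarithmic. Lemma \ref{pattern} now determines $r_1$.

If $g$ violates (d), then $\gamma_g$ has a subchain, starting or ending at one of its last $2\ell^3$ indices, with label in some $B(\sqrt\ell)z^{\pm1}B(\sqrt\ell)$. By Lemma \ref{pattern}, these $g$ have mass at most $Cn\ell^3\exp(4\delta\sqrt\ell-\delta\ell/2)$. This is less than $c_0n/8$ for large $\ell$.
\end{proof}

\subsection{Inserting half of a relation}
For each $(a,b)\in A'\times A'$, choose connectors $f,f'$ such that the three products
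$$a\cdot f\cdot u\cdot f'\cdot b,\qquad a\cdot f\cdot v\cdot f'\cdot b,\qquad a\cdot f\cdot h\cdot f^{-1}\cdot a^{-1}$$
are aligned. This is possible because the conditions of Lemma \ref{align} exclude at most five values of $f$, and then at most three values of $f'$. Name the two markers $fuf'$ and $fvf'$ as $z$ and $z'$ in such a way that
\begin{equation}\label{longer}
|az'b|\le|azb|.
\end{equation}
Give the pair $(a,b)$ the mass $\mu(a)\mu(b)$. There is a set $\mathcal Q\subset A'\times A'$ of mass at least $cn^2$ on which $f,z,z'$ are constant.

We may also assume that $az'b$ is $\ell^{3/2}$-tempered for every $(a,b)\in\mathcal Q$. Indeed, the map $(a,b)\mapsto az'b\in B(3n)$ is at most $Cn$-to-one by Lemma \ref{count}, and $\mu(a)\mu(b)\le e^{\delta|z'|}\mu(az'b)$. By \eqref{untempered}, the offending pairs have mass at most $Cn^2\exp(\delta\ell/2-\eta\ell^{3/2})$, which is negligible for large $\ell$.

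\begin{lem}\label{bounded}
The map $\mathcal Q\to G$, $(a,b)\mapsto azb$, is at most $N_1$-to-one, where $N_1$ is independent of $\Gamma,h,n$.
\end{lem}

\begin{proof}
Fix $x$ in the image, and choose a preimage $(\tilde a,\tilde b)$ with $\|\tilde a\|$ maximal. Let $(a,b)$ be any preimage, and put $r=\|\tilde a\|-\|a\|$. By Lemma \ref{count}, it suffices to bound the number of possible values of $r$.

\textbf{Case 1: $r\le\ell^2$.} As $a$ is tempered, $\|a\|\ge\epsilon n/2\ge\psi(r)+\beta$. Apply (O1) and Corollary \ref{land} to $\gamma_{\tilde a}$ and $\gamma_a$. For large $\ell$ we obtain
$$d(a,\gamma_{\tilde a})\le\psi(r)\le\sqrt\ell,\qquad d(a,\tilde a)\le\ell^3.$$
If $r_1\le r\le\|z\|-r_1$, then by (O2) this contradicts condition (c) for $\tilde a$. If $r\ge\|z\|+r_1$, apply (O3) and Corollary \ref{land} to $\gamma_{\tilde a}$ and $az\gamma_b$. We get $d(az,\gamma_{\tilde a})\le\sqrt\ell$, which contradicts condition (d) for $\tilde a$. Hence $r$ is within $r_1$ of $0$ or of $\|z\|$.

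\textbf{Case 2: $r>\ell^2$.} Put $x'=az'b$ and
$$k=xx'^{-1}=afh^{\pm1}f^{-1}a^{-1}\in\Gamma.$$
The chain $k\gamma_{x'}$ goes from $k$ to $x$. Since $kaz'=az$ and $a\cdot z'\cdot b$ is aligned, its trace contains all but a bounded part of $[az,x]_T$. By (O3), this trace shares a segment of length at least $\ell^2/2$ with the trace of $\gamma_{\tilde a}$. Both chains are $\ell^{3/2}$-tempered, and both traces have length at most $Cn\le Ce^{\delta\ell}$. So for large $\ell$, Lemma \ref{meet} gives $p\in\gamma_{\tilde a}$ and $p'\in k\gamma_{x'}$ with $d(p,p')\le R_0$.

By \eqref{longer} we have $d(k,x)=|x'|\le|x|$. Therefore
$$d(k,p')\le|x|-d(p',x)+3M\le|p|+R_0+3M,$$
and so
$$|k^{-1}\tilde a|\le|p|+d(p,\tilde a)+2R_0+3M\le|\tilde a|+R'.$$
By condition (b) for $\tilde a$, there are at most $s_0$ possibilities for $k$. On the other hand, $a\cdot f\cdot h\cdot f^{-1}\cdot a^{-1}$ is aligned, so
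$$\bigl|\,\|k\|-2\|a\|-2\|f\|-\|h\|\,\bigr|\le C.$$
Thus each $k$ allows only boundedly many values of $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{bounded} and Theorem \ref{pure},
$$cn^2\le\sum_{(a,b)\in\mathcal Q}\mu(a)\mu(b)\le N_1e^{\delta|z|}\mu(B(3n))\le Cne^{\delta\ell/2}.$$
Divide by $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $h\in\Gamma\setminus K(G)$ have length $\ell=\sys(\Gamma)$. Enlarge $\ell_0$ so that $e^{\delta\ell_0/2}\ge2C_*$. If $\ell\ge\ell_0$, then Proposition \ref{key} with $n=2C_*e^{\delta\ell/2}$ gives
$$\delta-\delta_{G/\Gamma}>(2C_*)^{-1}e^{-\delta\ell/2}.$$
Each of the finitely many elements of $B(\ell_0)\setminus K(G)$ has infinite normal closure. Choose in each of these closures an element of length at least $\ell_0$. Applying the proposition to the chosen elements gives a uniform positive gap when $\ell<\ell_0$.
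\end{proof}

\section{Proof of Theorem \ref{main}: the upper bound}

We kill a large power of the element $t$ fixed in Section 2. Quotients of this kind were used in \cite{HLY,DY2} to show that the gap can tend to zero. Let $\Gamma_j$ be the normal closure of $t^j$, and let $\tau$ be the stable translation length of $t$ in $X$. Define the \textit{overlap} $\ov(g)$ as the supremum, over $p\in G$, of the diameter of the nearest point projection of $\{1,g\}$ to $p\langle t\rangle$ in $X$. Then
\begin{equation}\label{ovsub}
\ov(g^{-1}g')\le\ov(g)+\ov(g').
\end{equation}
The same definitions apply to the orbit of a basepoint in any hyperbolic $G$-space. We need Greendlinger's lemma from geometric small cancellation theory.

\begin{lem}[{\cite[Theorem 3.5]{Cou}, \cite[Lemma 6.12]{LS}}]\label{green}
Let $G$ act on a geodesic hyperbolic space, and let $t$ be a loxodromic WPD element such that $\langle t\rangle$ is normal in $E(t)$. There is $C_0$ such that, for all large $j$, every nontrivial $k\in\Gamma_j$ has $\ov(k)\ge j\tau-C_0$.
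\end{lem}

In the cited statements, the additive loss depends only on the hyperbolicity constant and the radius of the cones. Distinct translates of the axis of $t$ have uniformly bounded overlaps. So a single rescaling of the space and a single radius serve for all large $j$, and $C_0$ is independent of $j$.

\subsection{Counting large overlaps}

\begin{lem}\label{ovglue}
There is $C_3$ such that every aligned product $x=g_1\cdot f_1\cdots g_k\cdot f_k$ with $f_i\in F$ satisfies $\ov(x)\le\max_i\ov(g_i)+C_3$.
\end{lem}

\begin{proof}
We may assume that $\ov(x)$ is large. Then a subsegment of $[1,x]$ of length $\ov(x)-O(1)$ stays within $O(1)$ of a coset $p\langle t\rangle$. No nontrivial power of $t_i$ is conjugate to a power of $t$. By \cite[Proposition 6]{BF}, a translate of $\langle t_i\rangle$ can stay this close to $p\langle t\rangle$ only along a length $O(1)$. As $\lambda$ is large, our subsegment cannot cover a whole connector. So all but a bounded part of it runs along a single factor $g_i$.
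\end{proof}

\begin{lem}\label{ovmass}
For all $m\ge1$ and all large integers $q$,
$$\mu\{g:m(g)=m,\ \ov(g)\ge q\tau\}\le Cm\,e^{-\delta|t^q|}.$$
\end{lem}

\begin{proof}
Let $g$ belong to this set, and write $\gamma_g=(x_0,\dots,x_m)$. Fix a large integer $N$, independent of $g$ and $q$. There are $t_*\in\{t^N,t^{-N}\}$, $p\in G$, and an integer $q'$ depending only on $q$, with $|q-Nq'|\le C$, such that the points
$$y_i=pt_*^i,\qquad0\le i\le q',$$
lie in this order within a bounded distance of $[1,g]$. The bound on the distance is independent of $N$.

Let $\xi_i$ be the projection of $\pi y_i$ to $[1,g]_T$. Let $n_i$ be the first index for which the projection of $\pi x_{n_i}$ is at or beyond $\xi_i$. Then $d_T(\pi x_{n_i},\xi_i)\le\Lambda$. Since $N$ is large, $[x_{n_i},x_{n_{i+1}}]_T$ and $[y_i,y_{i+1}]_T$ share a gate. Also $\rho(x_{n_i},x_{n_{i+1}})\le C_4$ for a constant $C_4$.

Fix $L$ with $\epsilon L>C_4$ and $\eta L\ge\delta|t^N|+1$. Call an index $i<q'$ \textit{quick} if $n_{i+1}-n_i\le L$. By Lemma \ref{gate}, $d(x_{n_i},y_i)\le C$ for each quick $i$.

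Consider the label $w=x_{n_0}^{-1}x_{n_{q'}}$. If no index is quick, then $w\in Z_{Lq'}$. Otherwise let $i$ be the first and $q'-1-i'$ the last quick index. Cutting the chain at $n_i$ and $n_{q'-i'}$ gives $w=w_1w_2w_3$, where
$$w_1\in Z_{Li},\qquad w_2\in B(C)\,t_*^{q'-i-i'}B(C),\qquad w_3\in Z_{Li'}.$$
(Note that $1\in Z_0$.) As these are consecutive labels on a chain, $|w|\ge|w_1|+|w_2|+|w_3|-4M$. Moreover $|w_2|\ge|t^q|-(i+i')|t^N|-C$. By Proposition \ref{slow}, the set $W$ of all possible $w$ satisfies
$$\mu(W)\le Ce^{-\eta Lq'}+Ce^{-\delta|t^q|}\sum_{i,i'\ge0}e^{-(\eta L-\delta|t^N|)(i+i')}\le Ce^{-\delta|t^q|}.$$
Apply Lemma \ref{pattern} at each possible index $n_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(2)}
For large $j$, put $q=\lfloor j/2\rfloor-q_0$, where the constant $q_0$ is chosen so that $2(q\tau+C_3)<j\tau-C_0$. Let $n=c_1e^{\delta|t^q|}$ and
$$E=\{g:n/2\le|g|\le n,\ \ov(g)<q\tau\}.$$
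By \eqref{fekete} and Lemma \ref{ovmass},
$$\mu(E)\ge cn-Cn^2e^{-\delta|t^q|}\ge cn/2,$$
provided that the constant $c_1$ is small.

Consider the sets $E_k$ of Lemma \ref{glue}. By \eqref{ovsub} and Lemmas \ref{green} and \ref{ovglue}, each $E_k$ injects into $G/\Gamma_j$. The quotient map does not increase lengths. So for $0\le s\le\delta$ and every $k$, the Poincar\'e series of $G/\Gamma_j$ at $s$ is at least
$$\Theta_{E_k}(s)\ge\bigl(c\,\Theta_E(s)/n\bigr)^k\ge\bigl(c\,e^{(\delta-s)n/2}\bigr)^k.$$
It therefore diverges at $s=\delta-C/n$ for a suitable $C$. Since $|t^j|\le2|t^q|+C$, we conclude that
$$\delta-\delta_{G/\Gamma_j}\le C/n\le Ce^{-\delta|t^j|/2}.$$
Clearly $\sys(\Gamma_j)\le|t^j|$. Comparing the last estimate with part (1) gives $\sys(\Gamma_j)\ge|t^j|-C$. The numbers $|t^j|$ tend to infinity with bounded increments, so the theorem follows. \qed

\section{Statistically convex-cocompact actions}

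In this section the action on $Y$ is only assumed to be proper. Section 2 and Lemma \ref{green} remain available.

\subsection{A ping-pong lemma}
Let $H$ and $P$ be as in Theorem \ref{scc}(1). Carry out the construction of Section 2 with $\sharp F\ge2\,\sharp P+3$.

We may assume that $P\cap\Omega=\emptyset$. Indeed, the elements with finite conjugacy class form a normal subgroup contained in the finite group $E(t_1)\cap E(t_2)$, and hence in $K(G)$. So every element of $P$ has a centralizer of infinite index. By B.~H.~Neumann's lemma, finitely many cosets of subgroups of infinite index cannot cover $G$. Thus some conjugate of $P$ misses $\Omega$, and we replace $P$ by it.

The next lemma gives a positive proportion of the points of any finite set a free direction. A similar principle is used for percolation by Choi and Seo \cite{CS}.

\begin{lem}\label{pingpong}
Every finite set $V\subset G$ has a subset $V'$ with $\sharp V'\ge c\,\sharp V$ for which the following holds. There are connectors $f_w$ and pairwise disjoint sets $U_w\subset G\setminus\{1\}$, for $w\in V'$, such that
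$$wf_wpf_w^{-1}w^{-1}\,(G\setminus U_w)\subset U_w\qquad\text{for all }p\in P.$$
\end{lem}

\begin{proof}
By Lemma \ref{gate} and properness, there is $V_0\subset V$ with $\sharp V_0\ge c\,\sharp V$ such that no gate lies in traces $[w,wf]_T$, $f\in F$, for two different $w\in V_0$.

Root $T$ at $\pi1$, and regard the direction away from the root as downward. For each $w\in V_0$, choose two connectors $f$ that suit every $p\in P$ and satisfy $(w^{-1}|f)\le\theta_1$. There is an integer $\beta'=O(1)$ such that the two traces $[w,wf]_T$ share at most $\beta'$ edges, and descend after at most $\beta'$ edges. Call their vertices at distance $\lfloor\lambda/2\rfloor$ from $\pi w$ the \textit{tips} of $w$. Let $T'$ be the finite tree spanned by the root and all tips. Mark one downward edge of $T'$ at each vertex that has one. The number of unmarked edges is one less than the number of leaves.

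The two tips of $w$ are reached from their last common ancestor by two descending paths of length at least $\lfloor\lambda/2\rfloor-\beta'$. Apart from its first $\beta'$ edges, each path lies in the corresponding trace. One of the paths begins with an unmarked edge. Let $e(w)$ be the last unmarked edge on that path. As $\lambda$ is large, the trace contains one of two gates determined by $e(w)$: the gate directly above $e(w)$, or the gate reached by descending from $e(w)$ along marked edges and skipping the first $\beta'$. So $w\mapsto e(w)$ is at most two-to-one, and $T'$ has at least $\sharp V_0/2$ leaves.

Every leaf is a tip. Hence we can choose $V'\subset V_0$ with $\sharp V'\ge\sharp V_0/4$, and one tip for each $w\in V'$, so that the chosen tips are distinct leaves. Let $f_w$ be the corresponding connector. Let $U_w$ be the preimage under $\pi$ of the part of $T$ at or below the chosen tip. These sets are disjoint and do not contain $1$.

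Finally, put $f=f_w$ and $\phi=fpf^{-1}$. By Lemma \ref{align}(2), $(\phi^{\pm1}|f)\ge\|f\|-O(1)$ and $\|\phi\|\ge2\|f\|-O(1)$. If $wy\notin U_w$, then $(y|f)\le\lambda/2+O(1)$, and hence $(y|\phi^{-1})\le\lambda/2+O(1)$. It follows that
$$(\phi y|\phi)=\|\phi\|-(y|\phi^{-1})\ge\|f\|.$$
Thus $(\phi y|f)\ge\|f\|-O(1)$, which gives $w\phi y\in U_w$.
\end{proof}

\subsection{Proof of Theorem \ref{scc}(1)}
An infinite normal subgroup $\Gamma$ is confined, with $P=\{h\}$ for any $h\in\Gamma\setminus K(G)$. So it suffices to treat $H$. Fix $r$ and $s>0$ with $\delta_{\mathcal O_r}<s<\delta$. (We have $\delta>0$, since $G$ contains a nonabelian free group.) For each $g$, fix a geodesic $[o,go]$ in $Y$ and put
$$V(g)=\{w\in G:d(wo,[o,go])\le r\}.$$

First consider the elements $g\in B(n)$ with $\sharp V(g)\le\alpha n$, where $\alpha>0$ is small. Start with $w_0=1$. Given $w_i$, follow the geodesic to its last point in the closed $r$-ball about $w_io$. If this point is not $go$, choose $w_{i+1}\in V(g)$ whose $r$-ball is met earliest after it. The elements $w_i$ are distinct. This writes $g$ as a product of $q\le\alpha n$ elements of $\mathcal O'=\mathcal O_r\cup B(2r)$, of total length at most $n+2rq$. The number of such $g$ is at most
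$$\sum_{q\le\alpha n}e^{s(n+2rq)}\Theta_{\mathcal O'}(s)^q.$$
As $\Theta_{\mathcal O'}(s)<\infty$, we can fix $\alpha$ so that this has growth rate less than $\delta$.

Now choose a shortest representative in each coset $Hg$. Let $A_n$ consist of the chosen $g\in B(n)$ with $\sharp V(g)>\alpha n$. For $g\in A_n$, apply Lemma \ref{pingpong} to $V(g)$, and order $V'$ by nearest points on $[o,go]$. For each $w\in V'$, choose $p_w\in P$ such that
$$k_w=wf_wp_wf_w^{-1}w^{-1}\in H.$$
For $w_1<\dots<w_q$ in $V'$, the product $k_{w_1}\cdots k_{w_q}$ lies in $U_{w_1}$. It therefore determines $w_1$ and, inductively, all the $w_i$. So the elements $k_{w_1}\cdots k_{w_q}g$ of $Hg$ are distinct. They have length at most $n+Cq$, because
$$|w_1|+|w_1^{-1}w_2|+\dots+|w_q^{-1}g|\le|g|+2rq.$$
Consequently
$$\sharp A_n\cdot\binom{\lceil c\alpha n\rceil}{q}\le\sharp B(n+Cq).$$
Taking $q=\lfloor\sigma n\rfloor$ with $0<\sigma<c\alpha$, we obtain
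$$\limsup_{n\to\infty}n^{-1}\ln\sharp A_n\le\delta+C\delta\sigma-\sigma\ln(c\alpha/\sigma).$$
For small $\sigma$ this is less than $\delta$. The two estimates together give $\delta_{G/H}<\delta$. \qed

\subsection{Proof of Theorem \ref{scc}(2)}
Let $t$ now be a contracting element for the action on $Y$. This means that $t$ has infinite order, $\langle t\rangle o$ is a quasigeodesic, and all geodesics far enough from it have uniformly bounded projection to it. Passing to a power, assume that $\langle t\rangle$ is normal in $E(t)$. Put $\mathbb X=\{gE(t)o:g\in G\}$.

By \cite[Theorems A, B and H]{BBF}, $G$ acts on a quasi-tree $\mathcal C$ in which $t$ is loxodromic and WPD. The space $\mathcal C$ contains, equivariantly, a quasi-isometric copy of each member of $\mathbb X$, and nearest point projections between distinct copies agree with those in $Y$ up to a bounded error. We compute $\ov$ in $\mathcal C$, using the copy of $o$ as basepoint.

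Suppose that the action is not SCC, and fix $r$ larger than the contraction constants of $\mathbb X$. Let $g\in\mathcal O_r$. The geodesic in the definition of $\mathcal O_r$ is either a point or stays at distance at least $r$ from every $Z\in\mathbb X$. Projections to $Z$ are coarsely Lipschitz. So the projection of $\{o,go\}$ to $Z$ has diameter bounded independently of $g$ and $Z$. Hence $\ov$ is bounded on $\mathcal O_r$.

By \eqref{ovsub} and Lemma \ref{green}, $\mathcal O_r$ injects into $G/\Gamma_j$ for large $j$. Thus
$$\delta_{G/\Gamma_j}\ge\delta_{\mathcal O_r}=\delta_G,$$
and the action is not growth tight. The other implication is part (1). \qed

\section{Some open questions}

Cocompactness enters Theorems \ref{main} and \ref{pure} through chains and the inequality \eqref{lip}. We have not proved these two theorems for SCC actions.

\begin{quest}
Do Theorems \ref{main} and \ref{pure} hold for every SCC action of an acylindrically hyperbolic group?
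\end{quest}

The proof of Proposition \ref{key} uses normality, for instance in \eqref{feketebar}.

\begin{quest}
For a geometric action and a subgroup $H$ confined by $P$, what is the optimal lower bound for $\delta_G-\delta_{G/H}$ in terms of $P$?
\end{quest}

\begin{thebibliography}{99}

\bibitem{AC} Y. Antol\'in and L. Ciobanu, \emph{Formal conjugacy growth in acylindrically hyperbolic groups}, Int. Math. Res. Not. (2017), 121--157.

\bibitem{ACT} G. Arzhantseva, C. Cashen and J. Tao, \emph{Growth tight actions}, Pacific J. Math. 278 (2015), 1--49.

\bibitem{AL} G. Arzhantseva and I. Lysenok, \emph{Growth tightness for word hyperbolic groups}, Math. Z. 241 (2002), 597--611.

\bibitem{Bal} S. Balasubramanya, \emph{Acylindrical group actions on quasi-trees}, Algebr. Geom. Topol. 17 (2017), 2145--2176.

\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015), 1--64.

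\bibitem{BF} M. Bestvina and K. Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002), 69--89.

\bibitem{CS} I. Choi and D. Seo, \emph{Percolation in acylindrically hyperbolic groups}, preprint, 2025.

\bibitem{Cou} R. Coulon, \emph{Detecting trivial elements of periodic quotients}, Bull. Soc. Math. France 146 (2018).

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem{DPPS} F. Dal'Bo, M. Peign\'e, J.-C. Picaud and A. Sambusetti, \emph{On the growth of quotients of Kleinian groups}, Ergodic Theory Dynam. Systems 31 (2011), 835--851.

\bibitem{DY1} L. Ding and W. Yang, \emph{Growth gaps for quotients by confined subgroups}, arXiv:2409.10268.

\bibitem{DY2} L. Ding and W. Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.

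\bibitem{DY3} L. Ding and W. Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.

\bibitem{Er} A. Erschler, \emph{Growth rates of small cancellation groups}, arXiv:math/0103178.

\bibitem{GH} R. Grigorchuk and P. de la Harpe, \emph{On problems related to growth, entropy, and spectrum in group theory}, J. Dynam. Control Systems 3 (1997), 51--89.

\bibitem{HLY} Z. He, J. Liu and W. Yang, \emph{Large quotients of group actions with a contracting element}, arXiv:2007.15825.

\bibitem{Hut} T. Hutchcroft, \emph{Self-avoiding walk on nonunimodular transitive graphs}, Ann. Probab. 47 (2019), 2801--2829.

\bibitem{Kerr} A. Kerr, \emph{Tree approximation in quasi-trees}, Groups Geom. Dyn. 17 (2023).

\bibitem{LS} X. Legaspi and M. Steenbock, \emph{Uniform growth in small cancellation groups}, arXiv:2405.14387.

\bibitem{MS} P. Mathieu and A. Sisto, \emph{Deviation inequalities for random walks}, Duke Math. J. 169 (2020), 961--1036.

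\bibitem{Osin} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016), 851--888.

\bibitem{Sam} A. Sambusetti, \emph{Growth tightness of free and amalgamated products}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 477--488.

\bibitem{Shu} A. Shukhov, \emph{On the dependence of the growth exponent on the length of the defining relation}, Math. Notes 65 (1999).

\bibitem{Sisto} A. Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016), 649--658.

\bibitem{Y1} W. Yang, \emph{Growth tightness for groups with contracting elements}, Math. Proc. Cambridge Philos. Soc. 157 (2014), 297--319; arXiv:1301.5623.

\bibitem{Y2} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), 7259--7323.

\end{thebibliography}

\end{document}
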